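\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bk}{\mathbf k}
\newcommand{\ii}{\mathrm i}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\Ev}{\mathsf{Ev}}
\newcommand{\pt}{\mathsf{pt}}
\newcommand{\vir}{\mathrm{vir}}
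\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sS}{\mathsf S}
\newcommand{\cP}{\mathcal P}
\newcommand{\fD}{\hat{\mathfrak D}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}

\title[Stationary descendants and quantum scattering diagrams]{Stationary descendants of Looijenga pairs and quantum scattering diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the logarithmic Gromov--Witten invariants of a Looijenga pair in every genus, with any number of point descendants and any class $\lambda_j$ (including $\lambda_0=1$), from the scattering diagram of its quantum mirror. The case of one point and the class $\lambda_g$ is the $q$-refined weak Frobenius structure theorem of Kennedy-Hunt, Shafi and Urundolil Kumaran. Our formula involves one universal weight for each descendant. We determine this weight by a finite recursion, starting from the conserved quantities of the intermediate long wave equation.
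\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry for log Calabi--Yau surfaces turns curve counting into algebra. Gross, Hacking and Keel \cite{GHK} build the mirror from a scattering diagram, and Bousseau \cite{BouM} quantizes it. The Frobenius structure theorems of Mandel \cite{Man} and of Kennedy-Hunt, Shafi and Urundolil Kumaran \cite{KSU2} then read descendant logarithmic Gromov--Witten invariants off products of theta functions.

The invariants reached in this way are special. They have a single point constraint, and in genus $g$ they carry the class $\lambda_g$, which kills every tropical curve with a cycle. When $\lambda_g$ is replaced by $\lambda_j$ with $j<g$, descendants force superabundant tropical curves to appear. This case is posed as an open problem, already for toric surfaces, in the introduction of \cite{KSU1}. In this paper we remove both restrictions, for every Looijenga pair.

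The input consists of primitive vectors $m=(m_1,\dots,m_n)$ in $M=\ZZ^2$, non-zero vectors $\vartheta=(r_1,\dots,r_s)$ in $M$, and non-negative integers $\bk=(k_1,\dots,k_\nu)$, where $n\geq0$ and $s,\nu\geq1$. We attach to it a geometric series and a combinatorial one. Throughout, $a\wedge b$ is the determinant, $|a|$ is the lattice length, and $q=e^{\ii u}$.

\subsection{Logarithmic Gromov--Witten invariants of $(Y_m,\partial Y_m)$}

Take a smooth projective toric surface $\overline Y_m$ with rays through all the $-m_j$ and $r_\alpha$. For each $j$, blow up an interior point $x_j$ of the divisor of $-m_j$, these points being distinct. Call the result $Y_m$, with exceptional curves $E_j$ and with boundary $\partial Y_m$ the strict transform of the toric boundary. If $p\in\NN^n$ satisfies $\sum p_jm_j=\sum r_\alpha$, there is a unique class $\beta_p$ with contact orders $\vartheta$ and $\beta_p\cdot E_j=p_j$.

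Let $\sM_{g,\vartheta,\nu}(Y_m,\beta_p)$ be the space of connected genus $g$ stable logarithmic maps with $s$ boundary markings of contact orders $\vartheta$ and $\nu$ interior markings; see \cite{AC,Chen,GS13}. Put $\Lambda=\sum_{j\geq0}(-u^2)^j\lambda_j$ and
\begin{equation}\label{eq:N}
\sN_\vartheta(\bk)=\sum_p t_1^{p_1}\cdots t_n^{p_n}\sum_{g\geq0}\int_{[\sM_{g,\vartheta,\nu}(Y_m,\beta_p)]^\vir}\Lambda\prod_{i=1}^\nu \ev_i^*(\pt)\,\psi_i^{k_i}.
\end{equation}
For dimension reasons, the only Hodge class which contributes in genus $g$ is $\lambda_{g-g_0}$, where
\[
g_0=\sum_{i=1}^\nu(k_i+1)-s+1.
\]
Thus every stationary descendant invariant with one class $\lambda_j$ is, up to sign, a coefficient of \eqref{eq:N}. The series of \cite{KSU2} is the case $\nu=1$, $g_0=0$.

We also use a disconnected series $\sN^\bullet_\vartheta(\bk)$. Partition the $s+\nu$ markings into blocks which each contain markings of both kinds, multiply the series \eqref{eq:N} of the blocks, and sum over all such partitions. We have $\sN^\bullet=\sN$ if $\nu=1$, and in general $\sN^\bullet$ determines $\sN$ by induction on $\nu$.

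\subsection{Quantum scattering diagrams with sources}\label{sec:sources}

In the quantum torus, where $\hat z^a\hat z^b=q^{a\wedge b/2}\hat z^{a+b}$, the elements $e_v=\hat z^v/(\ii u)$ satisfy
\[
[e_a,e_b]=[a\wedge b]_u\,e_{a+b},\qquad [\ell]_u=\frac2u\sin\frac{\ell u}{2}.
\]
Choose lines $L_j=\{P\in\RR^2: P\wedge m_j=c_j\}$ and points $Q_1,\dots,Q_\nu\in\RR^2$, such that the $c_j$ and the coordinates of the $Q_i$ are linearly independent over $\QQ$. Direct $L_j$ by $m_j$ and give it the Hamiltonian $\sum_{\ell\geq1}f_{j\ell}\,e_{\ell m_j}$, where
\begin{equation}\label{eq:f}
f_{j\ell}=\frac{(-1)^{\ell-1}}{\ell\,[\ell]_u}\,t_j^\ell .
\end{equation}
Up to translating the lines, these are the initial data of the diagram $S(\fD_m)$ of \cite{BouV,KSU2}.

We now make each $Q_i$ a source. For every $v\in M\setminus\{0\}$, add the ray $Q_i+\RR_{\geq0}v$ with Hamiltonian $y_{i,v}e_v$, where $y_{i,v}$ is a new variable. Then add outgoing rays until the diagram is consistent at every point other than the $Q_i$. Take the coefficient of $e_r$ in the sum of all the Hamiltonians, subtract its value at $y=0$, and call the resulting series $W_r$.

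For non-zero vectors $v_1,\dots,v_d$ with sum zero, the \emph{descendant vertex} $\sC_k(v_1,\dots,v_d)\in\QQ[[u]]$ is the one-point series $\sN_{(v_1,\dots,v_d)}(k)$ of a toric surface, that is, with $n=0$. We set $\sC_k=0$ on the empty tuple and on tuples with non-zero sum. Theorem~\ref{thm:B} describes $\sC_k$ without reference to geometry. Evaluate monomials in the $y_{i,v}$ by
\[
\Big\langle\prod_{i=1}^\nu y_{i,v_{i1}}\cdots y_{i,v_{id_i}}\Big\rangle_{\bk}=\prod_{i=1}^\nu\sC_{k_i}(v_{i1},\dots,v_{id_i}),
\]
and extend this rule term by term to series.

\begin{maintheorem}\label{thm:A}
For all $m$, $\vartheta$ and $\bk$,
\[
\sN^\bullet_\vartheta(\bk)=\big\langle W_{r_1}\cdots W_{r_s}\big\rangle_{\bk}.
\]
On the right, only finitely many monomials contribute to the coefficient of each $t_1^{p_1}\cdots t_n^{p_n}$.
\end{maintheorem}

\subsection{The descendant vertex}

Let $\sigma=\pm1$. A \emph{$\sigma$-path} from $a$ to $r$ is a sequence $\gamma=(v_1,\dots,v_l)$ in $M$, with $l\geq1$, whose partial sums $b_i=a+v_1+\dots+v_i$ satisfy
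\[
b_l=r,\qquad \sigma\,v_i\wedge b_{i-1}>0\quad(1\leq i\leq l),\qquad \sigma\,v_i\wedge v_{i+1}\geq0\quad(1\leq i<l).
\]
The $b_i$ then form a convex lattice path in the triangle with vertices $0,a,r$, so the set $\Pi^\sigma(a,r)$ of $\sigma$-paths is finite. If the maximal runs of parallel steps in $\gamma$ have lengths $l_1,l_2,\dots$, put
\[
\mathsf w(\gamma)=\frac{1}{l_1!\,l_2!\cdots}\prod_{i=1}^l[\sigma\,v_i\wedge b_{i-1}]_u .
\]

\begin{maintheorem}\label{thm:B}
The descendant vertex $\sC_k$ is the only symmetric function, on tuples of non-zero vectors with sum zero, with the following properties.
\begin{enumerate}
\item It vanishes on tuples of length greater than $k+2$.
\item For all non-zero $r_1,\dots,r_s$ whose sum $a$ is non-zero,
\begin{equation}\label{eq:ward}
\sum_{\sigma=\pm1}\sigma\sum_{\alpha=1}^s\ \sum_{\gamma\in\Pi^\sigma(a,r_\alpha)}\mathsf w(\gamma)\,\sC_k(\gamma,r_1,\dots,r_{\alpha-1},r_{\alpha+1},\dots,r_s)=0 .
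\end{equation}
\item On tuples of horizontal vectors it is given by the explicit formula \eqref{eq:horizontal}. These values are the coefficients of the $k$th Hamiltonian of the intermediate long wave hierarchy.
\end{enumerate}
Each value of $\sC_k$ is computed from these properties in finitely many steps.
\end{maintheorem}

\subsection*{Interpretation in the Gross--Siebert program}

The part of $W_r$ which is linear in $y$ records the quantum theta function $\hat\vartheta_r$; see Lemma~\ref{lem:theta}. On tuples of the maximal length $k+2$, the function $\sC_k$ is the symmetrised product in the quantum torus. If $\nu=1$ and $k_1=s-2$, only these two leading terms contribute, and Theorem~\ref{thm:A} becomes \cite[Theorem A]{KSU2}:
\begin{equation}\label{eq:KSU}
\sN_\vartheta(s-2)=\frac1{s!}\sum_{\omega\in S_s}\big\langle\hat\vartheta_{r_{\omega(1)}},\dots,\hat\vartheta_{r_{\omega(s)}}\big\rangle .
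\end{equation}
Here the bracket is the constant term of the product. So the series $W_r$ are non-linear extensions of the quantum theta functions, and they govern the whole stationary theory.

At $u=0$ the Hodge classes disappear, and the quantum diagram becomes a classical one in the sense of \cite{GPS}. The theorems then compute the stationary descendant invariants of $(Y_m,\partial Y_m)$ in all genera with no Hodge insertion. For general $u$, the coefficients of \eqref{eq:N} make up the stationary theory of the threefold $Y_m\times\AAA^1$, equivariant for the scaling of $\AAA^1$. The logarithmic curve/sheaf conjectures of \cite{MR1} lead one to expect rationality in $q$, and we obtain it unconditionally.

\begin{maincorollary}\label{cor:C}
The coefficient of each $t_1^{p_1}\cdots t_n^{p_n}$ in $\sN_\vartheta(\bk)$ lies in the ring
\[
\QQ(\ii)\big[u^{\pm1},\,q^{\pm1/2},\,(1-q^\ell)^{-1}:\ell\geq1\big].
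\]
\end{maincorollary}

The proof of Theorem~\ref{thm:A} uses the two degenerations of \cite{GPS,BouV,KSU2}. There, unwanted tropical curves are excluded by the vanishing of $\lambda_g$, and we need a substitute. At a vertex with no point constraint, the evaluation cycle has codimension at most one and lies in a level set of a character. It is therefore a multiple of that level set. A cycle in the tropical curve which avoids the point constraints then gives a $\Gm$-symmetry of all the gluing conditions, and the contribution vanishes. For Theorem~\ref{thm:B}, we compute one invariant twice, with an incoming line on either side of the point.

\subsection{Future directions}

We do not treat descendants of the unit or of divisors. Their vertices are free to move, and our vanishing argument does not apply to them. For general tuples we give a recursion for $\sC_k$ and not a closed formula. Relation \eqref{eq:ward} resembles the condition for an infinite sum of slope-ordered monomials to be central in the enveloping algebra of the quantum torus, which may suggest such a formula.

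\subsection{Related work}
\begin{itemize}
\item For toric surfaces, the case $\bk=0$ with any $g_0$ is Bousseau's theorem \cite{BouT}, and the case $g_0=0$ with any $\bk$ is proved in \cite{KSU1}. Mandel and Ruddat \cite{MRu} treat descendants when no superabundant curves occur. For Hirzebruch surfaces, \cite{CJMR} expresses stationary descendants through one-point invariants, which are taken as input. Individual toric invariants can in principle be computed, one genus at a time, from \cite{RU,HMPPS}.
\item Scattering diagrams with rays issuing from marked points appear in Gross's work on $\PP^2$ in genus zero \cite{Gro}. Cutting a tropical curve at its marked points into trees with one end, and the use of moments and the Menelaus relation, go back to Mikhalkin \cite{Mik1,Mik2}.
\item Do and Parker \cite{DP} use incoming tropical rays to obtain constraints on the topological vertex from the quantum torus Lie algebra. Relation \eqref{eq:ward} is in the same spirit.
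\item The link between double ramification cycles and the intermediate long wave equation is Buryak's theorem \cite{Bur1,Bur2}. To make it explicit we use the transformation of \cite{SAK}, in a form suggested by the Lax operator of \cite{BR}.
\end{itemize}

\section{Logarithmic Gromov--Witten theory and tropical curves}

\subsection{Looijenga pairs and toric invariants}

After corner blow-ups and a deformation, every Looijenga pair has the form $(Y_m,\partial Y_m)$; see \cite[Proposition 1.3]{GHK}. Corner blow-ups preserve our invariants by \cite{AW}. They do not affect $\psi_i$, the cotangent class on the space of maps, because the $i$th interior marking is constrained to lie away from the boundary. We therefore refine the fan of $\overline Y_m$ whenever convenient.

We need toric invariants with point conditions on the boundary. Let $\kappa=(\kappa_{j\ell})$, for $1\leq j\leq n$ and $\ell\geq1$, be non-negative integers, almost all zero, with $\sum\ell\kappa_{j\ell}m_j=\sum r_\alpha$. Consider maps to $\overline Y_m$ with the same $s+\nu$ markings as before and, for all $j$ and $\ell$, a further $\kappa_{j\ell}$ markings of contact order $-\ell m_j$. We call the new markings \emph{fixed}, and the $s$ original boundary markings \emph{free}. Insert the integrand of \eqref{eq:N}, and at each fixed marking insert $\ell$ times the point class of its boundary divisor. Let $\overline\sN_{\vartheta,\kappa}(\bk)$ be the resulting sum over all genera. Treating the $f_{j\ell}$ as independent variables, put
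\[
\overline\sN_\vartheta(\bk)=\sum_\kappa\overline\sN_{\vartheta,\kappa}(\bk)\prod_{j,\ell}\frac{f_{j\ell}^{\kappa_{j\ell}}}{\kappa_{j\ell}!}.
\]
We form $\overline\sN^\bullet$ from $\overline\sN$ as we formed $\sN^\bullet$ from $\sN$.

A space of genus $g$ stable logarithmic maps to a Looijenga pair has virtual dimension $g-1$ plus the number of markings. Hence the Hodge class in $\sC_k(v_1,\dots,v_d)$ is $\lambda_{g+d-k-2}$. This proves property (1) of Theorem~\ref{thm:B}.

\subsection{The degeneration formula}

We use projective simple normal crossings degenerations $\mathcal X\to\AAA^1$ which are either toric, or blow-ups of toric ones along sections of the horizontal boundary. The tropicalisation is a polyhedral decomposition $\cP$ of $\RR^2$. Each component of the central fibre, with its induced boundary, is a Looijenga pair. This remains true after base change and subdivision.

Let $h\colon\Gamma\to\cP$ be a rigid tropical curve in the sense of \cite{ACGS}. Each vertex carries a genus, a curve class and a set of interior markings, and is \emph{pointed} if this set is non-empty. The unbounded edges, or \emph{legs}, correspond to the boundary markings; interior markings do not count as edges. No edge is contracted, since its length could then be varied. Write $v_{V,E}\in M$ for the vector of an edge $E$ pointing away from a vertex $V$, and $w(E)=|v_{V,E}|$.

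After a base change, subdivide $\cP$ and $\Gamma$ so that $h$ sends vertices to vertices and edges onto edges. A vertex $V$ then determines a component $X_V$ and a space $\sM_V$ of stable logarithmic maps to it. An edge $E$ determines a boundary curve $D_E\cong\PP^1$, whose interior $D_E^\circ$ is the complement of two points. Choose a coordinate $\zeta_{V,E}\colon D_E^\circ\to\Gm$ which vanishes at the point to the right of $E$, as seen from $V$. We arrange that $\zeta_{V',E}=\zeta_{V,E}^{-1}$ when $E$ joins $V$ to $V'$.

Let $\Ev_V$ be a sufficiently fine smooth toric modification of $\prod_{E\ni V}D_E$, and replace $\sM_V$ by a logarithmic modification which maps to it. Let $Z_V$ be the pushforward to $\Ev_V$ of $[\sM_V]^\vir$, capped with $\Lambda$ and with the insertions of the interior markings on $V$. Finally, let $\TT=\prod_ED_E^\circ$, the product over all edges and legs. Choose a smooth toric compactification $\overline\TT$ to which all the projections extend, giving $\pi_V\colon\overline\TT\to\Ev_V$.

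\begin{theorem}[{\cite{ACGS}, \cite{Ran}, \cite[Sections 8 and 12]{MR1}; see also \cite{MR2}}]\label{thm:deg}
Specialise each point class along a section which meets the central fibre in the interior of a component, or of a boundary curve in the case of a fixed marking. Then an invariant of the general fibre is the sum, over rigid tropical curves $h$, of
\begin{equation}\label{eq:deg}
\frac{\prod_{E\text{ bounded}}w(E)}{|\Aut(h)|}\int_{\overline\TT}\ \prod_V\pi_V^*Z_V\prod_{E\text{ fixed}}w(E)\,\zeta_{E}^*(\pt),
\end{equation}
where $\zeta_E\colon\overline\TT\to D_E$ is the projection. Only those $h$ occur for which each constrained marking is assigned to the component, or boundary curve, met by its section.
\end{theorem}

In these references the integral is written against the strict transform of the diagonal; the projection formula turns it into \eqref{eq:deg}. We have used that $\Lambda$ is multiplicative over the vertices, whatever the genus of the graph.

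\subsection{Unpointed vertices}

For an unpointed vertex $V$, put
\[
\chi_V=\prod_{E\ni V}\zeta_{V,E}^{\,w(E)}.
\]
We take $\Ev_V$ fine enough that $\chi_V$ extends to a morphism $\Ev_V\to\PP^1$.

\begin{lemma}\label{lem:menelaus}
If $V$ is unpointed of genus $g$, then only the term $\lambda_g$ of $\Lambda$ contributes to $Z_V$, and $Z_V=\mu_V\,\chi_V^*(\pt)$ for some $\mu_V\in\QQ u^{2g}$.
\end{lemma}

\begin{proof}
Away from its origin, the tropicalisation of $(X_V,\partial X_V)$ has linear charts with transition maps in $SL_2(\ZZ)$; see \cite[Section 1]{GHK}. So a tangent vector $v$ at a point $P$ has a well-defined \emph{moment} $P\wedge v$, which we take to be zero at the origin. The moment is constant along an edge. The tropicalisation of a stable logarithmic map is balanced at each vertex away from the origin, by \cite[Lemma 2.1]{GS22}. Summing over the vertices shows that the moments of its legs add up to zero.

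The moment of the leg corresponding to $E$ is the tropicalisation of $\zeta_{V,E}^{w(E)}\circ\ev$. Hence the logarithmic map $\chi_V\circ\ev\colon\sM_V\to\PP^1$ has zero tropicalisation, so its image lies in $\Gm$. As $\sM_V$ is proper, this image is finite.

Let $d$ be the valency of $V$. We have shown that $Z_V$ is supported on finitely many fibres of $\chi_V$ over $\Gm$, which have dimension $d-1$. The class $\lambda_j\cap[\sM_V]^\vir$ has dimension $d-1+g-j$. Its pushforward therefore vanishes if $j<g$, and is a combination of components of these fibres if $j=g$. Each such component is the closure of a translate of the identity component of $\ker\chi_V$. So they all have the same class, which is a rational multiple of $\chi_V^*(\pt)$.
\end{proof}

\begin{lemma}\label{lem:parallel}
Let $V$ be unpointed with $Z_V\neq0$. Suppose that $X_V$ has a ruling $\pi\colon X_V\to\PP^1$ such that $\partial X_V$ consists of two sections and the fibres over $0$ and $\infty$. Suppose that every other singular fibre has two components, one meeting each section, and that $D_E$ is a section for all $E\ni V$. Then one of the following holds.
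\begin{enumerate}
\item The vertex has genus zero and two edges, one for each section, of the same weight $w$. Moreover $Z_V$ is $1/w$ times the diagonal.
\item The vertex is univalent, and its class is a multiple of a component of a singular fibre over $\Gm$.
\end{enumerate}
\end{lemma}

\begin{proof}
The composite of a map in $\sM_V$ with $\pi$ is a logarithmic map to $\PP^1$ with all contact orders zero, so it is constant on the curve. The image of $\sM_V$ in $\Ev_V$ thus has dimension at most one. By Lemma~\ref{lem:menelaus}, the valency is at most two.

The curve class has degree zero on each component of the fibres over $0$ and $\infty$. So if it is not a multiple of the fibre class, the curves lie in a singular fibre over $\Gm$. The image of $\sM_V$ is then finite, so $V$ is univalent and we are in case (2).

If the class is $w$ times a fibre, there is one edge of weight $w$ for each section, and $Z_V$ is a multiple of the diagonal. We find the multiple by restricting to a general fibre. Its trivial normal bundle contributes $(-1)^g\lambda_g$, and $\lambda_g^2=0$ for $g>0$. In genus zero there is a single cover, with $w$ automorphisms.
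\end{proof}

We call a vertex as in case (1) \emph{trivial}. Its factor $1/w$ cancels the weight of one bounded edge, so trivial vertices may be erased in \eqref{eq:deg}.

Let $\Gamma^\circ$ be the complement of the pointed vertices in $\Gamma$. The next lemma replaces the vanishing property of $\lambda_g$.

\begin{lemma}\label{lem:trees}
If \eqref{eq:deg} is non-zero, then each component of $\Gamma^\circ$ has no cycle and at most one free leg.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:menelaus}, the integrand is pulled back along
\begin{equation}\label{eq:Phi}
\Phi=(\pi_V,\chi_V,\zeta_E)\colon\ \overline\TT\longrightarrow\prod_{V\text{ pointed}}\Ev_V\times\prod_{V\text{ unpointed}}\PP^1\times\prod_{E\text{ fixed}}D_E .
\end{equation}
Suppose that $\Gamma^\circ$ contains a cycle, or a path joining two free legs. Orient it, and let $N$ be a common multiple of its weights. Let $\theta\in\Gm$ scale $\zeta_{V,E}$ by $\theta^{N/w(E)}$ if the path leaves $V$ along $E$, and by $\theta^{-N/w(E)}$ if it enters $V$ along $E$. Let $\theta$ fix the other coordinates. This is a non-trivial one-parameter subgroup of $\TT$, and $\Phi$ is invariant under it. So the image of $\Phi$ has smaller dimension than $\overline\TT$, and the integral vanishes.
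\end{proof}

\section{Scattering diagrams and tropical curves}

In this section the $f_{j\ell}$ are independent variables.

\subsection{Quantum scattering diagrams}

A ray or line with primitive direction $v$ carries a Hamiltonian $H$, which is a series in the $e_{\ell v}$ with $\ell\geq1$. A path crossing it with velocity $b$ picks up the automorphism $\exp(\sigma\ad H)$, where $\sigma$ is the sign of $v\wedge b$. A diagram is \emph{consistent} at a point if the composite along a small loop about that point is the identity. Any one monomial involves finitely many variables. So the diagram of Section~\ref{sec:sources} is constructed order by order, as in \cite[Theorem 6]{KS} and \cite[Theorem 1.4]{GPS}.

Suppose the rays arriving at a point have total Hamiltonian $\sum_a\phi_ae_a$. Consistency determines the total Hamiltonian of the rays leaving it, which has the form
\begin{equation}\label{eq:S}
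\sum_{d\geq1}\frac1{d!}\sum_{a_1,\dots,a_d}\sS(a_1,\dots,a_d)\,\phi_{a_1}\cdots\phi_{a_d}\,e_{a_1+\dots+a_d}.
\end{equation}
Here $\sS$ is symmetric, and each of its values is a polynomial in the $[\ell]_u$ with rational coefficients. We have $\sS(a)=1$. For $d\geq2$, we have $\sS=0$ if the $a_i$ are all parallel or have sum zero.

\begin{theorem}[Bousseau]\label{thm:bousseau}
Let $a_1,\dots,a_d$ be non-zero and not all parallel, with sum $a\neq0$. Let $\sM_g$ be the space of genus $g$ stable logarithmic maps to a toric surface with contact orders $(-a_1,\dots,-a_d,a)$. Then
\[
\sS(a_1,\dots,a_d)=\sum_{g\geq0}u^{2g}\int_{[\sM_g]^\vir}(-1)^g\lambda_g\prod_{i=1}^d|a_i|\,\ev_i^*(\pt).
\]
\end{theorem}

Indeed, both sides count trivalent rational tropical curves with $d$ ends on general lines, with weight $[|b\wedge b'|]_u$ at a vertex with incoming vectors $b,b'$. For the right side this is \cite[Theorem 6]{BouT}. For the left side see \cite{FS} and \cite[Section 6]{BouV}.

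\subsection{From scattering diagrams to trees}

\begin{definition}\label{def:tree}
A \emph{tree} is a finite connected graph without cycles, oriented towards one unbounded edge called the \emph{root}, with a map to $\RR^2$. Each edge carries a non-zero vector in $M$ and maps to a segment, ray or line in that direction. We require the following.
\begin{enumerate}
\item At each vertex, the incoming vectors are not all parallel, and their sum is the outgoing vector.
\item Each edge which does not start at a vertex is a \emph{leaf} of one of two kinds. A \emph{finite leaf} starts at some $Q_i$ with any vector $v$, and has variable $y_{i,v}$. An \emph{infinite leaf} comes from infinity along some $L_j$ with vector $\ell m_j$, where $\ell\geq1$, and has variable $f_{j\ell}$.
\end{enumerate}
A tree may consist of a single edge. Its \emph{weight} is the product of the variables of its leaves and of the values $\sS(V)$ of $\sS$ on the incoming vectors at its vertices, divided by the number of its automorphisms.
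\end{definition}

By (1), the moment $P\wedge v$ of an edge is the sum of the moments of the leaves which flow into it. These are $Q_i\wedge v$ for a finite leaf and $\ell c_j$ for an infinite one.

\begin{lemma}\label{lem:closed}
There is no non-empty finite graph mapping to $\RR^2$, balanced at its vertices and with no contracted edge, all of whose ends are leaves as in Definition~\ref{def:tree}.
\end{lemma}

\begin{proof}
Let $v_i$ be the sum of the vectors of the finite leaves at $Q_i$, and let $p_jm_j$ be the sum of those of the infinite leaves on $L_j$. Summing moments over the vertices gives
\begin{equation}\label{eq:moment}
\sum_jp_jc_j+\sum_iQ_i\wedge v_i=0 .
\end{equation}
By linear independence, all the $p_j$ and $v_i$ vanish. So the image is compact, and the vectors of the edges leaving any given point of the plane sum to zero. This is impossible at an extreme point of the convex hull of the image, where those vectors lie in a strictly convex cone.
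\end{proof}

\begin{lemma}\label{lem:W}
The series $W_r$ is the sum of the weights of the trees which have root vector $r$ and at least one finite leaf.
\end{lemma}

\begin{proof}
No vertex of a tree maps to a point $Q_i$. Otherwise an edge entering that vertex, together with everything flowing into that edge, would contradict Lemma~\ref{lem:closed}. So the diagram is consistent at every vertex of every tree.

We claim that the diagram is the union of the roots of all trees, where a root with vector $r$ carries $e_r$ times the weight of its tree. In degree one in the variables, these are the initial rays and lines. The claim follows in higher degrees by induction from \eqref{eq:S}. The term $d=1$ continues a root through a point. A term with $d\geq2$ joins the roots of $d$ trees of lower degree at a new vertex, and $1/d!$ accounts for the new automorphisms. Finally, subtracting the value at $y=0$ removes the trees with no finite leaf.
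\end{proof}

\subsection{From trees to tropical curves}

Take trees $T_1,\dots,T_s$ with root vectors $r_1,\dots,r_s$, each with a finite leaf. Suppose that, for each $i$, they have in total between $2$ and $k_i+2$ leaves at $Q_i$, whose vectors sum to zero. Joining these leaves at a new pointed vertex $V_i$ gives a balanced tropical curve $\Gamma$, which we call \emph{admissible}. It may be disconnected or have cycles. Its roots are free legs, and its infinite leaves are unlabelled fixed legs. Let $f^\Gamma$ be the product of the variables of the infinite leaves, and let $\sC_{k_i}(V_i)$ be the value of $\sC_{k_i}$ on the vectors at $V_i$.

\begin{proposition}\label{prop:admissible}
There are finitely many admissible curves with a given $f^\Gamma$, and
\begin{equation}\label{eq:admissible}
\big\langle W_{r_1}\cdots W_{r_s}\big\rangle_\bk=\sum_{\Gamma\text{ admissible}}\frac{f^\Gamma}{|\Aut(\Gamma)|}\prod_{i=1}^\nu\sC_{k_i}(V_i)\prod_{V\text{ unpointed}}\sS(V).
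\end{equation}
\end{proposition}

\begin{proof}
The formula follows from Lemma~\ref{lem:W} and Theorem~\ref{thm:B}(1), because $\Aut(\Gamma)=\prod\Aut(T_\alpha)$.

For any balanced curve, sum the absolute values of the first coordinates of the edges crossing a general vertical line. By balancing, the sum does not depend on the line. The same holds for second coordinates and horizontal lines. Hence, for every $P\in\RR^2$,
\begin{equation}\label{eq:bound}
\sum_{h(V)=P}\ \sum_{E\ni V}\|v_{V,E}\|_1\leq\sum_{E\text{ a leg}}\|v_E\|_1 .
\end{equation}
Given $f^\Gamma$, the number of leaves is bounded, and hence so is the number of vertices. By \eqref{eq:bound} there are finitely many combinatorial types. A type determines the moment of each edge, hence the line containing it, hence the position of each vertex.
\end{proof}

\subsection{Broken lines}

Let $\hat\vartheta_r^{Q}$ be the sum of the final monomials of the quantum broken lines, in the diagram with $y=0$, which come from infinity in the direction $r$ and end at $Q$. We take the exponent on a broken line to be its direction of travel, so the initial monomial is $\hat z^{-r}$. The opposite convention differs by the automorphism $\hat z^v\mapsto\hat z^{-v}$, which preserves constant terms of products.

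\begin{lemma}\label{lem:theta}
We have $\displaystyle\hat\vartheta_r^{Q_i}=\sum_v\frac{\partial W_r}{\partial y_{i,v}}\Big|_{y=0}\hat z^{-v}$.
\end{lemma}

\begin{proof}
Consider a tree with exactly one finite leaf, and the path from that leaf to the root. Two non-parallel rays of the diagram with $y=0$ meet at a point whose coordinates lie in the $\QQ$-span of the $c_j$. The path avoids such points, since its moment involves $Q_i$. So each bend occurs on a family of parallel rays, with total Hamiltonian $H$, say.

To first order in $y$, consistency at the bend turns $e_b$ into $\exp(\sigma\ad H)e_b$. The operator $\ad H$ is skew for the pairing given by the constant term of a product. Hence the coefficient of $\hat z^{b'}$ in $\exp(\sigma\ad H)\hat z^b$ equals that of $\hat z^{-b}$ in $\exp(-\sigma\ad H)\hat z^{-b'}$. So the reversed path is a broken line with the same coefficient, and every broken line arises in this way.
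\end{proof}

\section{From logarithmic Gromov--Witten invariants to tropical curve counts}

\subsection{Toric surfaces}

\begin{proposition}\label{prop:toric}
With the $f_{j\ell}$ independent variables, $\overline\sN^\bullet_\vartheta(\bk)=\langle W_{r_1}\cdots W_{r_s}\rangle_\bk$.
\end{proposition}

\begin{proof}
Each component of an admissible curve has a pointed vertex and a free leg, and the summand in \eqref{eq:admissible} is multiplicative over components. So it suffices to show that $\overline\sN_\vartheta(\bk)$ is the part of that sum over connected curves. Fix $\kappa$. Dividing by $\prod\kappa_{j\ell}!$ amounts to forgetting the labels of the fixed legs.

\emph{The degeneration.} We first move the $c_j$ and $Q_i$ to nearby rational values. By \eqref{eq:bound}, only finitely many relations \eqref{eq:moment} can arise from subgraphs of curves with the given legs. So Lemma~\ref{lem:closed} remains true for such subgraphs. Each of the finitely many possible admissible types is realised on a set of configurations defined by rational linear equations and inequalities. The original configuration lies on no rational hyperplane, so a small move does not change which types are realised.

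Choose $\cP$ so that its one-skeleton contains the $L_j$ and all the admissible curves, and its vertices include the $Q_i$ and the vertices of those curves. After rescaling and refining, $\cP$ defines a toric degeneration of the required kind. Specialise the $i$th interior point to the component of $Q_i$. For a fixed marking with index $j$, specialise the point to the boundary curve given by the end of $L_j$ in the direction $-m_j$.

\emph{The curves which contribute.} Suppose that \eqref{eq:deg} is non-zero for $h$. The curve is balanced, its pointed vertices map to the $Q_i$, and its fixed legs lie on the $L_j$. By Lemmas~\ref{lem:trees} and~\ref{lem:closed}, each component of $\Gamma^\circ$ has no cycle and exactly one free leg. Orient it towards that leg. By Lemma~\ref{lem:parallel}, an unpointed vertex whose edges are all parallel is trivial. After erasing the trivial vertices, the components of $\Gamma^\circ$ are trees in the sense of Definition~\ref{def:tree}. Each has a finite leaf, since $\Gamma$ is connected.

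\emph{Their contribution.} Every edge is now exactly one of the following: an edge at a pointed vertex, a fixed leg, or the outgoing edge $E_V$ of an unpointed vertex $V$. Following the orientation, we can solve for the coordinate on $D_{E_V}$ from the value of $\chi_V$, in $w(E_V)$ ways. So the map $\Phi$ of \eqref{eq:Phi} is generically finite of degree $\prod w(E_V)$. Every bounded edge and every fixed leg enters exactly one unpointed vertex. Hence \eqref{eq:deg} equals
\[
\frac1{|\Aut(h)|}\prod_{i=1}^\nu\deg Z_{V_i}\prod_{V\text{ unpointed}}\Big(\mu_V\,w(E_V)\prod_{E\text{ entering }V}w(E)\Big),
\]
where $\deg$ is the degree of the zero-dimensional part.

The number $\mu_Vw(E_V)$ is the integral of $Z_V$ against the point classes of the incoming edges. Now sum over the genera of the vertices. By Theorem~\ref{thm:bousseau} the bracket becomes $\sS(V)$, and by definition $\deg Z_{V_i}$ becomes $\sC_{k_i}(V_i)$. The latter vanishes if $V_i$ has valency greater than $k_i+2$, so only admissible curves remain.

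Conversely, a connected admissible curve becomes rigid when it is subdivided at the preimages of the vertices of $\cP$. No other subdivision is rigid, since a further bivalent vertex could slide. So each connected admissible curve occurs once, with its weight from \eqref{eq:admissible}.
\end{proof}

\subsection{Blow-ups}

\begin{proposition}\label{prop:blowup}
The substitution \eqref{eq:f} turns $\overline\sN_\vartheta(\bk)$ into $\sN_\vartheta(\bk)$.
\end{proposition}

\begin{proof}
We use the degeneration of \cite[Section 5.3]{GPS}. We may assume that the distinct divisors $D_\rho$ containing some $x_j$ are disjoint. Blow up $\overline Y_m\times\AAA^1$ along each $D_\rho\times\{0\}$, and then along the strict transforms of the $\{x_j\}\times\AAA^1$. Let $\mathcal E_j$ be the exceptional divisors of the second step. The general fibre is $Y_m$. The central fibre is the union of $\overline Y_m$, which corresponds to the origin of $\RR^2$, and one ruled surface over each $D_\rho$. The fibre of this ruling over $x_j$ is $F_j\cup E_j$, where $F_j$ meets $\overline Y_m$. Specialise all the points to $\overline Y_m$, so that the pointed vertices map to the origin.

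Suppose that \eqref{eq:deg} is non-zero for $h$. A character of the torus is a rational function on the total space. Its divisor is supported on the boundary, the central fibre and the $\mathcal E_j$. Taking the degree of this divisor on the class $\beta_V$ of a vertex gives
\[
\sum_{E\ni V}v_{V,E}=\sum_j(\beta_V\cdot\mathcal E_j)\,m_j .
\]
The number $\beta_V\cdot\mathcal E_j$ vanishes unless $h(V)\in-\RR_{>0}m_j$. So the moments $h(V)\wedge v_{V,E}$ sum to zero at every vertex. They vanish on the edges at pointed vertices.

Cut a component of $\Gamma^\circ$ at an edge $E$. By Lemma~\ref{lem:trees} it falls into two pieces, one of which does not reach infinity. Summing the moments over the vertices of that piece shows that $E$ has moment zero. Thus every edge lies on a ray from the origin.

Let $V$ be a vertex with $h(V)\neq0$, and subdivide $\cP$ along the ray through $h(V)$. The primitive character vanishing on this ray gives a ruling of $X_V$ as in Lemma~\ref{lem:parallel}. So $V$ is trivial or univalent. It follows that $\Gamma$ has a single vertex over the origin, from which chains of trivial vertices run outwards. Each chain ends in a leg or in a univalent vertex. The edge of such a vertex points to the origin, so its class is $\ell F_j$ for some $j$ and $\ell$.

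Let $\kappa_{j\ell}$ be the number of vertices of class $\ell F_j$, so that $p_j=\sum_\ell\ell\kappa_{j\ell}$. Each $\kappa$ arises from exactly one rigid curve, up to the genera of its vertices. For a vertex of class $\ell F_j$, the cycle $Z_V$ is a multiple of a point. Summed over the genus, this multiple is
\[
\sum_{g\geq0}u^{2g}\int_{[\sM_V]^\vir}(-1)^g\lambda_g=\frac{(-1)^{\ell-1}}{\ell\,[\ell]_u};
\]
see \cite[Section 5]{BouV} or \cite[Section 4]{KSU2}. The point class and the weight $\ell$ of the edge make up the insertion at a fixed marking of the central vertex. That vertex therefore contributes $\overline\sN_{\vartheta,\kappa}(\bk)$, and the automorphisms contribute $1/\prod\kappa_{j\ell}!$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The equality follows from Propositions~\ref{prop:toric} and~\ref{prop:blowup}. Only finitely many $\kappa$ correspond to a given $p$, so finiteness follows from Proposition~\ref{prop:admissible}.
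\end{proof}

\section{Vertex contributions}

\subsection{Moving a line across the point}

We first check that $\Pi^\sigma(a,r)$ is finite. The inequalities defining a $\sigma$-path say that $v_{i+1}$ lies in the cone spanned by $v_i$ and $b_i$. So all the steps lie in the cone spanned by $v_1$ and $a$, and they turn in a fixed sense. Hence the $b_i$ rotate monotonically from $a$ to $r$, through an angle less than $\pi$, and do not cross the chord $[a,r]$ away from the origin. They therefore lie in the triangle with vertices $0,a,r$.

\begin{proposition}\label{prop:ward}
The descendant vertex satisfies \eqref{eq:ward}.
\end{proposition}

\begin{proof}
Write $a=\ell m_1$ with $m_1$ primitive and $\ell\geq1$. Apply Proposition~\ref{prop:toric} with $n=\nu=1$, setting $f=f_{1\ell}$ and the other $f_{1\ell'}$ to zero, and working modulo $f^2$. Translate the picture so that $Q_1=0$. Let $\sigma$ be the sign of the moment $P\wedge a$ for $P\in L_1$.

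The rays from $Q_1$ do not cross one another, and every other ray has the same moment as the initial term $fe_a$. Such a ray, with vector $b$, lies on a line which meets $\RR_{>0}v$ exactly when $\sigma\,v\wedge b>0$. It meets $\RR_{>0}v$ before $\RR_{>0}v'$ exactly when $\sigma\,v\wedge v'>0$. On crossing a half-line $\rho$ from $Q_1$, its Hamiltonian is transformed by
\[
\exp\Big(\sigma\ad\sum_{v\in\rho}y_{1,v}e_v\Big).
\]
Expanding these exponentials gives
\[
W_r=y_{1,r}+f\sum_{\gamma=(v_1,\dots,v_l)\in\Pi^\sigma(a,r)}\mathsf w(\gamma)\,y_{1,v_1}\cdots y_{1,v_l}.
\]
So the coefficient of $f$ in $\overline\sN_\vartheta(k)$ is
\begin{equation}\label{eq:oneline}
\sum_{\alpha=1}^s\ \sum_{\gamma\in\Pi^\sigma(a,r_\alpha)}\mathsf w(\gamma)\,\sC_k(\gamma,r_1,\dots,r_{\alpha-1},r_{\alpha+1},\dots,r_s).
\end{equation}
We may choose $L_1$ on either side of $Q_1$, so \eqref{eq:oneline} is independent of $\sigma$.
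\end{proof}

\subsection{Horizontal tuples}

Put $v_0=(1,0)$, and let $a_1,\dots,a_d$ be non-zero integers with sum zero. Take commuting variables $\epsilon_1,\dots,\epsilon_d$ with $\epsilon_i^2=0$, and put $U=\sum\epsilon_i$. For $I\subset\{1,\dots,d\}$ write $a_I=\sum_{i\in I}a_i$. Let $\sB$ be the linear operator which multiplies $\prod_{i\in I}\epsilon_i$ by $\ii ua_I/(q^{a_I}-1)$, read as $1$ if $a_I=0$. The equation
\begin{equation}\label{eq:phi}
e^\varphi=1+\eta\,(\sB\varphi-U),\qquad\varphi=\sum_{j\geq1}\varphi_j\eta^j,
\end{equation}
determines the $\varphi_j$ recursively. For instance, $\varphi_1=-U$ and $\varphi_2=-\sB U-U^2/2$. Finally, put
\[
K_j=\frac{\xi^j}{(\xi+1)\cdots(\xi+j)}\in\QQ[[\xi]],\qquad K_0=1.
\]

\begin{proposition}\label{prop:horizontal}
Writing square brackets for the extraction of a coefficient,
\begin{equation}\label{eq:horizontal}
\sC_k(a_1v_0,\dots,a_dv_0)=-u^{2(d-k-2)}\,\big[\xi^{k+2}\epsilon_1\cdots\epsilon_d\big]\sum_{j=1}^{k+2}j\,K_j\,\varphi_j .
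\end{equation}
\end{proposition}

\begin{proof}
\emph{Reduction to double ramification cycles.} Take the toric surface to be $\PP^1\times\PP^1$. The curves lie in the horizontal line through the chosen point, whose trivial normal bundle contributes $(-1)^g\lambda_g$. Fixing the image of the interior marking in that line identifies the maps with rubber maps. Every non-constant component has special points over both $0$ and $\infty$, so $\psi$ is pulled back from $\overline{\mathcal M}_{g,d+1}$. Since the Hodge class that contributes is $\lambda_{g+d-k-2}$, we obtain
\begin{equation}\label{eq:DR}
u^{2(k+2-d)}\,\sC_k(a_1v_0,\dots,a_dv_0)=\sum_{g\geq0}(-u^2)^g\int_{\mathrm{DR}_g(0,a_1,\dots,a_d)}\lambda_g\,c(\mathbb E^\vee)\,\psi^k ,
\end{equation}
where $\mathbb E$ is the Hodge bundle.

Now let $U$ be a function of $x$, and put
\[
\tau=e^{u\partial_x},\qquad\sB=\frac{u\partial_x}{\tau-1}.
\]
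Substituting $U=\sum\epsilon_ie^{\ii a_ix}$ recovers the earlier meaning of $\sB$. By a \emph{local functional} we mean the integral of a power series in $u$ whose $u^j$ coefficient is a differential polynomial in $U$ with $j$ derivatives.

We use the following results of Buryak \cite{Bur1}, for the cohomological field theory $c(\mathbb E^\vee)$. There are Poisson commuting local functionals
\[
H_k=\int\Big(\frac{U^{k+2}}{(k+2)!}+O(u^2)\Big)dx,\qquad H_1=\int\Big(\frac{U^3}6+\frac12U(\sB-1)U\Big)dx,
\]
such that, after the substitution above, the right side of \eqref{eq:DR} is the coefficient of $\epsilon_1\cdots\epsilon_d$ in $H_k$. Up to a translation in $x$ and a rescaling of time, the flow of $H_1$ is the intermediate long wave equation
\begin{equation}\label{eq:ILW}
\dot U=uJ_x,\qquad J=\tfrac12U^2+\sB A,\qquad A=\tfrac12(\tau+1)U .
\end{equation}
By \cite[Lemma 2.5]{Bur2}, a homogeneous functional with a positive number of derivatives which commutes with $\int U^3dx$ is zero. Looking at the lowest order in $u$, it follows that a local functional conserved by \eqref{eq:ILW} is determined by its value at $u=0$.

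Define $\varphi$ by \eqref{eq:phi} in this setting. It remains to show that each $\int\varphi_j\,dx$ is conserved, and that $-\sum jK_j\varphi_j=e^{\xi U}-1$ at $u=0$.

\emph{Conservation.} Put $X=\eta^{-1}e^\varphi$, so that $U=\sB\varphi-X+\eta^{-1}$. Then
\[
\dot U=(\sB-X)\dot\varphi,\qquad uX_x=X\,(\tau-1)(U+X).
\]
Let $R=\frac12X\tau(X)+AX+J$. Using the second identity,
\begin{align*}
(\sB-X)(\tau-1)R&=uR_x-X(\tau-1)R\\
&=X\tau(X)\Big(\tfrac12(\tau^2-1)U-(\tau-1)A\Big)\\
&\qquad+X\Big(uA_x+A\,(\tau-1)U-(\tau-1)J\Big)+uJ_x .
\end{align*}
Both large brackets vanish, by the definitions of $A$ and $J$. The operator $\sB-X=-\eta^{-1}(1+O(\eta))$ is invertible. Hence $\dot\varphi=(\tau-1)R$, which is a total $x$-derivative.

\emph{The value at $u=0$.} Here $\sB=1$. Write a prime for the derivative in $U$. Differentiating \eqref{eq:phi} gives
\[
(e^\varphi-\eta)\varphi'=-\eta,\qquad(e^\varphi-\eta)\,\eta\partial_\eta\varphi=e^\varphi-1 .
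\]
So $\eta\partial_\eta\varphi=1+(\eta^{-1}-1)\varphi'$. This says that $\varphi_1'=-1$ and $j\varphi_j=\varphi_{j+1}'-\varphi_j'$. We also have $jK_j=\xi(K_{j-1}-K_j)$. For $G=1-\sum_{j\geq1}jK_j\varphi_j$, summation by parts gives
\[
G'=-\xi\Big(\varphi_1'+\sum_{j\geq1}K_j(\varphi_{j+1}'-\varphi_j')\Big)=\xi G .
\]
Since $G=1$ at $U=0$, we conclude that $G=e^{\xi U}$.
\end{proof}

\subsection{The recursion and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Property (1) was shown in Section 2.1, and properties (2) and (3) are Propositions~\ref{prop:ward} and~\ref{prop:horizontal}. We show that they determine $\sC_k(v_1,\dots,v_d)$. We use descending induction on $d\leq k+2$, and for fixed $d$, descending induction on the number $N\leq d$ of entries equal to $v_0$.

If all entries are horizontal, apply (3). Otherwise we may assume that $v_1\wedge v_0\neq0$. Apply \eqref{eq:ward} to
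\[
(r_1,\dots,r_d)=(v_0,v_2,\dots,v_d),\qquad a=v_0-v_1 .
\]
Paths with at least two steps involve longer tuples, whose values are known. The one-step paths contribute
\begin{equation}\label{eq:onestep}
\sum_{\alpha:\ r_\alpha\wedge a\neq0}[r_\alpha\wedge a]_u\ \sC_k(r_1,\dots,r_\alpha-a,\dots,r_d).
\end{equation}
If $r_\alpha\neq v_0$, the tuple has at least $N+1$ entries equal to $v_0$, so its value is known. The $N+1$ terms with $r_\alpha=v_0$ add up to
\[
(N+1)\,[v_1\wedge v_0]_u\ \sC_k(v_1,\dots,v_d).
\]
The coefficient is a unit in $\QQ[[u]]$, so we can solve for $\sC_k(v_1,\dots,v_d)$. Each step uses finitely many earlier values, and the induction has bounded depth.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The ring in question contains $[\ell]_u^{\pm1}$ for $\ell\neq0$, the values of $\sS$, and the values \eqref{eq:horizontal}. The recursion divides only by integers and by the $[\ell]_u$, so the ring contains all values of $\sC_k$. Theorem~\ref{thm:A} gives the claim for $\sN^\bullet$, and the claim for $\sN$ follows by induction on $\nu$.
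\end{proof}

We now recover \eqref{eq:KSU}. On tuples of length $d=k+2$, the recursion uses only the vanishing of \eqref{eq:onestep} and the horizontal values. These values equal $1$, by \eqref{eq:DR} and $\lambda_g^2=0$ for $g>0$. The symmetrised product in the quantum torus has both properties, because $e_{-a}$ commutes with any product of monomials of total degree $a$. Therefore
\[
\sC_{d-2}(v_1,\dots,v_d)=\frac1{d!}\sum_{\omega\in S_d}\hat z^{v_{\omega(1)}}\cdots\hat z^{v_{\omega(d)}},
\]
which is the vertex multiplicity of \cite{KSU1}.

Let $\nu=1$ and $k_1=s-2$. Each $W_r$ vanishes at $y=0$, so by Theorem~\ref{thm:B}(1) only the linear terms contribute to Theorem~\ref{thm:A}. Lemma~\ref{lem:theta} then gives \eqref{eq:KSU} for the translated lines. To any fixed order in the $t_j$, we may take the $c_j$ so small that the broken lines avoid a disc about the origin containing all crossings of rays. Outside that disc the diagram is $S(\fD_m)$ with each ray split into parallel rays, and this does not change the theta functions.

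\subsection{Examples}

\begin{example}
By \eqref{eq:horizontal} and $SL_2(\ZZ)$-invariance, $\sC_1(v,-v)=\Omega(|v|)$, where
\[
\Omega(\ell)=\frac{\ell}{2u}\cot\frac{\ell u}2-\frac1{u^2}=-\frac{\ell^2}{12}+O(u^2).
\]
For $k=1$, $r_1=(1,0)$ and $r_2=(0,\ell)$, relation \eqref{eq:ward} reads
\[
[\ell]_u\big(\Omega(\ell)-\Omega(1)\big)+\frac12\sum_{j=1}^{\ell-1}[j]_u[\ell-j]_u=0 .
\]
This can also be checked directly, by summing a geometric series. It is a test in all genera of properties (2) and (3), whose proofs are independent.
\end{example}

\begin{example}
Set $u=0$ and $\Delta=|a\wedge r|$. The middle point of a two-step path from $a$ to $r$ cuts the triangle with vertices $0,a,r$ into three pieces. Let their doubled areas be $x,y,z$, with $z$ opposite the origin. The path has weight $xy$, halved if $z=0$, and
\[
2xy=x(\Delta-x)+y(\Delta-y)-z(\Delta-z).
\]
The right side extends to an even function on $M/(\ZZ a+\ZZ r)$. Summing it over this group shows that the two-step paths have total weight
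\[
\frac{\Delta}{24}\big(\Delta^2-|a|^2-|r|^2+|a-r|^2\big).
\]
Now take $n=1$, $r_1+r_2=m_1$ and $\Delta=r_1\wedge r_2>0$. Proposition~\ref{prop:blowup} and \eqref{eq:oneline} give a genus one invariant of the non-toric pair $(Y_m,\partial Y_m)$, with no Hodge class:
\[
\int_{[\sM_{1,(r_1,r_2),1}(Y_m,\beta_1)]^\vir}\ev^*(\pt)\,\psi=\frac{\Delta}{24}\big(\Delta^2-1-|r_1|^2-|r_2|^2\big).
\]
\end{example}

\end{document}
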